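\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\newcommand{\ho}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fA}{\mathfrak{A}}
\DeclareMathOperator{\Der}{D^b}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Id}{id}

\title[A stable form of the DK conjecture]{Quotient categories, flops, and a stable form of the DK conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

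\begin{abstract}
Bondal, Orlov and Kawamata conjectured that K-equivalent smooth projective varieties are derived equivalent. We prove a stable form of this conjecture together with its converse. A birational map $X\dashrightarrow Y$ is a K-equivalence if and only if, for some $N$, its product with the identity of $\Af^N$ extends to a derived equivalence between compact orbifolds containing $X\times\Af^N$ and $Y\times\Af^N$. The equivalence comes from a factorization into weighted flops. In the same way, K-inequalities correspond to fully faithful functors. No hypothesis on the dimension or on the exceptional locus is needed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Meinhardt and Partsch \cite{MP} showed that two smooth projective varieties are isomorphic in codimension one exactly when their derived categories agree modulo complexes supported in codimension two. This applies, for instance, to birational Calabi--Yau manifolds. The main problem relating derived categories to birational geometry asks for much more. Call a birational map $f:X\dashrightarrow Y$ a \emph{K-equivalence} if $K_X=K_Y$ on a common resolution, and a \emph{K-inequality} if $K_X\ge K_Y$. The DK conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka02} predicts an equivalence $\Der(Y)\cong\Der(X)$ in the first case and an embedding $\Der(Y)\hookrightarrow\Der(X)$ in the second.

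Equivalences have been constructed for threefold flops \cite{Br}, for toric flops \cite{Ka05}, locally for symplectic resolutions \cite{Kal}, for balanced variations of GIT quotients \cite{HL,BFK}, and for birational hyperk\"ahler varieties of $K3^{[n]}$-type \cite{MSYZ}. Each of these results depends on special geometry. The prediction for K-inequalities has recently been disproved in every dimension at least three \cite{ZZ}. For a general map there are two ways to break the problem into steps, and both have a defect. Birational minimal models are connected by flops \cite{Ka08}, but the intermediate varieties are singular and the flops are not classified. Weak factorization \cite{AKMW,Wl03} has explicit smooth steps, but the canonical divisor goes up and down along the way.

We show that both defects disappear after multiplication by an affine space. Instead of replacing $\Der(X)$ and $\Der(Y)$ by quotients, we exhibit $\Der(X\times\Af^N)$ and $\Der(Y\times\Af^N)$ as two quotients of the derived category of one compact orbifold. We work over $\mathbb{C}$. Precise definitions are given in Section 2. Roughly, a weighted flip or flop replaces one weighted projective bundle by another over the same smooth base, and a functor extends a birational map if it agrees with that map on the structure sheaves of general points.

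\begin{theorem}\label{main}
For a birational map $f:X\dashrightarrow Y$ of smooth projective varieties, or of projective orbifolds, the following are equivalent.
\begin{enumerate}
\item The map $f$ is a K-equivalence.
\item For some $N$ there are orbifold compactifications $\overline X\supset X\times\Af^N$ and $\overline Y\supset Y\times\Af^N$ such that $f\times\Id:\overline X\dashrightarrow\overline Y$ is a composition of weighted flops of compact orbifolds.
\item For some $N$ there are orbifold compactifications $\overline X\supset X\times\Af^N$ and $\overline Y\supset Y\times\Af^N$ and a Fourier--Mukai equivalence $\Der(\overline Y)\to\Der(\overline X)$ extending $f\times\Id$.
\end{enumerate}
\end{theorem}

The inequality part of the conjecture also becomes true.

\begin{theorem}\label{mainineq}
Theorem \ref{main} remains valid if one replaces K-equivalence by K-inequality, weighted flops by weighted flips, and equivalence by fully faithful functor.
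\end{theorem}

Thus (2) and (3) hold for any two birational smooth minimal models. They also hold for a projective orbifold without stabilizers in codimension one and any projective crepant resolution of its coarse space. This is a stable derived McKay correspondence in all dimensions. In the Calabi--Yau case one can keep the canonical bundle trivial at the price of compactness.

\begin{cor}\label{CY}
Let $X$ and $Y$ be birational smooth projective varieties with trivial canonical bundle. For some $N$, the products $X\times\Af^N$ and $Y\times\Af^N$ are dense open subsets of derived equivalent orbifolds with trivial canonical bundle.
\end{cor}

The method also covers the singular varieties of the minimal model program. A projective variety $Z$ with klt singularities has a resolution by a projective orbifold $X$ on which $K_{X/Z}$ is effective and integral. The total space $\VV(K_{X/Z})$ of the associated line bundle is birational to $Z\times\Af^1$, and its canonical divisor is pulled back from $Z$. We call it a \emph{stable crepant model} of $Z$.

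\begin{theorem}\label{singular}
Let $f:Z\dashrightarrow Z'$ be a birational map of projective klt varieties with $K_Z\ge K_{Z'}$, for example a sequence of flips and divisorial contractions. Let $V$ and $V'$ be stable crepant models of $Z$ and $Z'$. For some $N$ there are orbifold compactifications $\overline V\supset V\times\Af^{N-1}$ and $\overline{V'}\supset\Af^{N-1}\times V'$ and a fully faithful functor $\Der(\overline{V'})\to\Der(\overline V)$ extending $f\times\Id_{\Af^N}$. It is an equivalence if $K_Z=K_{Z'}$.
\end{theorem}

These results fall short of the DK conjecture itself, which concerns $N=0$. Our compactifications are orbifolds even when $X$ and $Y$ are varieties, we do not show that they are projective, and our functors need not preserve the complexes supported on the boundary. By \cite{ZZ}, some stabilization is unavoidable in Theorem \ref{mainineq}.

The starting point of the proof is a small example. If $E$ is the exceptional curve of the blown-up affine plane, then $\VV(E)$ is the resolved conifold, and its flop contains $\Af^2\times\Af^1$. So one extra coordinate turns a blow-up into a flop. Doing this along a whole weak factorization gives non-separated spaces, because the discrepancy rises and falls repeatedly. We therefore write the discrepancy as a sum of $N$ divisors, each of which first increases strictly and then decreases strictly (Section 3). This unimodality is what the valuative criterion needs (Section 4).

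Several ingredients are borrowed. Adding a coordinate to make a GIT problem Calabi--Yau is standard in toric geometry, see for example \cite{KS}. Satriano and Usatine \cite{SU} absorb discrepancies in another way, by Artin stacks. The open sets of Section 4 are modelled on the sectional sets of Bia\l ynicki-Birula and Sommese \cite{BBS}. The functor attached to a single wall comes from the window theorems of \cite{Se,HL,BFK}. What is new is the unimodal decomposition, and its use to pass through an entire factorization with compact spaces and a monotone canonical divisor.

\section{Weighted blow-ups and weighted flips}

\subsection{Orbifolds}
An \emph{orbifold} is an irreducible smooth separated Deligne--Mumford stack of finite type which contains a dense open subscheme. It is \emph{compact} if it is proper, and \emph{projective} if its coarse space is projective. A \emph{compactification} of $W$ is a compact orbifold containing $W$ as an open substack.

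Birational orbifolds are identified at their generic points. We fix a rational form of top degree, so canonical divisors are actual divisors. We compare $\QQ$-divisors on birational projective orbifolds after pulling them back to a common model, and we often omit pullbacks from the notation. The total space of $\ho(G)$ is denoted by $\VV(G)$. The canonical section identifies it with the trivial bundle away from $G$. If $G$ is a divisor on $W$, the canonical divisor of $\VV(G)$ is the pullback of $K_W-G$.

On an orbifold we have $\Der=\Perf$. For compact orbifolds this is a smooth and proper dg category \cite{BLS}. Hence dg functors and their natural transformations correspond to perfect kernels and morphisms of kernels \cite{BZFN}. Such a Fourier--Mukai functor $\Phi:\Der(Y)\to\Der(X)$ \emph{extends} $f:X\dashrightarrow Y$ if $\Phi(\ho_{f(x)})\cong\ho_x$ for all closed points $x$ of a dense open subscheme.

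\subsection{Weighted blow-ups and their walls}
We use the description of weighted blow-ups by extended Rees algebras \cite{QR,Wl22}. A \emph{weighted centre} on an orbifold $W$ is a filtration $\ho_W=I_0\supset I_1\supset\cdots$ with $C=V(I_1)$ irreducible and with the following local form. \'Etale locally along $C$ there are part of a coordinate system $x_1,\dots,x_c$ and positive integers $w_1,\dots,w_c$ such that $I_d$ is generated by the monomials $x^u$ with $\sum w_iu_i\ge d$. Put $I_d=\ho_W$ for $d<0$ and $|w|=\sum w_i$. The \emph{wall} of the centre is the smooth stack
\[ \pi:\fW=\Big[\Spec_W\bigoplus_{d\in\mathbb{Z}}I_dT^d\Big/\Gm\Big]\longrightarrow W.\]
Locally the algebra is generated by $e=T^{-1}$, of degree $-1$, and $x_i'=x_iT^{w_i}$, of degree $w_i$. The relations are $x_i=x_i'e^{w_i}$. Let $\fE=\{e=0\}$.

The complement of $\fE$ is a copy of $W$. The complement of $\{x_1'=\dots=x_c'=0\}$ is the \emph{weighted blow-up} $W'$. It is an orbifold, projective if $W$ is, and with $E=\fE\cap W'$ we have
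\[ K_{W'}=K_W+(|w|-1)E.\]
The locus $\fW\setminus(W\cup W')=\{e=x'=0\}$ is called the \emph{core}. Divisors $A$ on $W$ and $A+dE$ on $W'$ are the restrictions of the divisor $\pi^*A+d\fE$ on $\fW$.

For $c=1$ the orbifold $W'$ is the root stack of order $w_1$ along $C$. We allow the \emph{trivial blow-up} $c=w_1=1$. Then $W'\cong W$ and $E=C$, but $W$ and $W'$ are still different open substacks of $\fW$.

\begin{lemma}\label{arcs}
Let $R=k[[z]]$ with $k\supset\mathbb{C}$ algebraically closed. Let $\gamma:\Spec R\to W$ send the generic point outside $C$, and put $\nu=\inf_{d>0}\ord(I_dR)/d$. Then $\nu$ is rational. The lifts $\tilde\gamma$ of $\gamma$ to $\fW$ are classified up to isomorphism by $s=\ord\tilde\gamma^*\fE$, which can be any element of the value group with $0\le s\le\nu$. The lift factors through $W$ if and only if $s=0$, and through $W'$ if and only if $s=\nu$.
\end{lemma}
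\begin{proof}
If $\gamma$ misses $C$, then $\nu=0$ and the lift is unique. Otherwise $\nu=\min_i\ord(x_i)/w_i$. Since $\Gm$-torsors over $R$ are trivial, a lift is a solution $(e,x')$ in $R$ of $x_i=x_i'e^{w_i}$, taken up to the action of $R^\times$. Some $x_i$ is nonzero, so $e\ne0$ and $e$ determines $x'$. A solution with given $e$ exists if and only if $\ord e\le\nu$. Some $x_i'$ is a unit if and only if equality holds.
\end{proof}

\subsection{Weighted flips}
Let $W$ be a projective orbifold, and let $\cR$ be a finitely generated $\mathbb{Z}$-graded $\ho_W$-algebra. Assume that $Q=\Spec_W\cR$ is smooth and that $F=V(\cR_{>0})\cap V(\cR_{<0})$ is nonempty and connected. Write $\eta^+$ for the sum of the positive degrees in the conormal bundle of $F$, and $-\eta^-$ for the sum of the negative ones.

\begin{defin}\label{flip}
A birational map $M^+\dashrightarrow M^-$ of orbifolds is a weighted flip if there is a smooth stack $\fM$ containing $M^+$, $M^-$ and some $[Q/\Gm]$ as above as dense open substacks, such that
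\[ \fM\setminus M^+=[V(\cR_{>0})/\Gm],\qquad \fM\setminus M^-=[V(\cR_{<0})/\Gm],\qquad \eta^+\ge\eta^->0.\]
It is a weighted flop if $\eta^+=\eta^-$.
\end{defin}

When all degrees are $\pm1$, these are the standard flips and flops. An exceptional locus is allowed to be a divisor.

\begin{prop}\label{windows}
A weighted flip induces a fully faithful dg functor $\Der(M^-)\to\Der(M^+)$ which extends it. For a weighted flop this functor is an equivalence.
\end{prop}
\begin{proof}
Let $\cG_\eta\subset\Perf(\fM)$ consist of the complexes whose derived restriction to $F$ has $\Gm$-weights in $[0,\eta)$. We claim that the restriction functors $\cG_{\eta^\pm}\to\Perf(M^\pm)$ are equivalences.

Suppose first that $\fM=[Q/\Gm]$. Pull $Q$ back to the frame bundle of $W$, which is affine over the coarse space. This presents $\fM$ as the quotient of a smooth quasi-projective variety by $\mathrm{GL}_n\times\Gm$. The two removed loci are the attracting and the repelling set of the fixed locus of the central $\Gm$. We can now apply the window theorem (\cite{HL}, Theorem 2.10; see also \cite{BFK}). It says that restriction to the complement of such a stratum is an equivalence on the complexes whose weights along the fixed locus lie in a given set of $\eta$ consecutive integers. Here $\eta$ is the absolute value of the total weight of the conormal bundle of the stratum. This is the claim.

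In general $\fM$ is covered by $[Q/\Gm]$ and $M^+\cap M^-$. Likewise $M^\pm$ is covered by $M^\pm\cap[Q/\Gm]$ and $M^+\cap M^-$, and the overlap is the same. The weight condition involves only the first open set. So the claim follows from Zariski descent for the dg categories of perfect complexes.

The required functor is $\Perf(M^-)\cong\cG_{\eta^-}\subset\cG_{\eta^+}\cong\Perf(M^+)$. A general point $x$ is closed in $\fM$ and does not lie on $F$. Hence $\ho_x$ belongs to both windows and is sent to itself.
\end{proof}

\section{Unimodal decomposition of the discrepancy}

The aim of this section is a factorization along which the discrepancy splits into unimodal pieces. The pieces will have fractional coefficients on the coarse spaces, so we first introduce roots.

\subsection{Root stacks}
Let $V$ be an orbifold with a simple normal crossing (snc) divisor $D=\sum D_i$. A \emph{stacky blow-up} $V'\to V$ is one of the following two operations. The first is the blow-up of a smooth irreducible centre having normal crossings with $D$, and in this case we put $w=1$. The second is the root of some order $w$ along a component of $D$. We denote the exceptional divisor by $E$.

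\begin{lemma}\label{roots}
Let $\widetilde V$ be the root stack of $V$ with orders $m_i$ along the $D_i$, and let $m$ be a common multiple of the $m_i$. Let $\widetilde V'$ be the root stack of $V'$ with order $m$ along $E$ and order $m_i$ along the strict transform of each $D_i$ other than the centre. Then $\widetilde V'$ is a weighted blow-up of $\widetilde V$ whose weights are among the numbers $wm$ and $wm/m_i$.
\end{lemma}
\begin{proof}
The pullback of $D_i$ to $\widetilde V'$ is divisible by $m_i$, so there is a morphism $\widetilde V'\to\widetilde V$. Let $I_d$ be the ideal of functions on $\widetilde V$ which vanish to order at least $d$ along the exceptional divisor of $\widetilde V'$.

Choose \'etale coordinates on $V$ such that the $D_i$ are coordinate hyperplanes and the centre is $\{x_i=0,\ i\in S\}$. Put $m_i=1$ for the remaining coordinates. In the coordinates $y_i=x_i^{1/m_i}$ of $\widetilde V$, the filtration $I_\bullet$ is the weighted centre which gives $y_i$ the weight $wm/m_i$ for $i\in S$. Both its blow-up and $\widetilde V'$ are toric orbifolds in these coordinates. Both are obtained from the cone with generators $m_i\mathbf e_i$ by star subdivision with the new generator $wm\sum_{i\in S}\mathbf e_i$. The resulting local isomorphisms are generically the identity, so they glue.
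\end{proof}

For a smooth variety $V$ with snc boundary $D$, let $V(m)$ be the root stack of order $m$ along every component of $D$. Then $K_{V(m)}=K_V+D-\frac1mD$.

\begin{lemma}\label{ascent}
Let $X$ be a projective orbifold, $U\subset X$ a dense open subscheme, and $U\to T$ a morphism to a projective variety. There is a smooth projective variety $X'\supset U$ with snc boundary $X'\setminus U$ which maps to $T$ and to the coarse space of $X$, and which has the following property. For every integer $b$ and every sufficiently divisible $m$, the orbifold $X'(m)$ is obtained from $X$ by weighted blow-ups with centres disjoint from $U$ and with all weights at least $b$.
\end{lemma}
\begin{proof}
Principalization of ideals is functorial for \'etale maps (\cite{Ko}, Chapter 3), so it applies to orbifolds. We use it to make $X\setminus U$ an snc divisor and to resolve the map to $T$. The centres are smooth, avoid $U$, and have normal crossings with the earlier exceptional divisors.

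If $X$ is not a variety, we then apply functorial destackification \cite{BR}. It provides further stacky blow-ups, trivial over $U$, after which the coarse space is smooth with snc boundary and the orbifold is a root stack along this boundary. Let $X'$ be the final coarse space.

Now apply Lemma \ref{roots} to each of these steps in turn. At each step choose the new root order divisible by $b$ times all earlier orders. We obtain weighted blow-ups with weights at least $b$, ending in a root stack of $X'$ with certain orders $m_i$. If $m$ is divisible by all $bm_i$, we reach $X'(m)$ by further roots of orders $m/m_i\ge b$.
\end{proof}

\subsection{The decomposition}

\begin{prop}\label{unimodal}
Let $f:X\dashrightarrow Y$ be a birational map of projective orbifolds. Let $G_X$ and $G_Y$ be effective divisors on them with $K_X-G_X\ge K_Y-G_Y$. Then $f$ has a factorization
\[ X=W_0\dashrightarrow W_1\dashrightarrow\dots\dashrightarrow W_l=Y\]
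into weighted blow-ups of projective orbifolds and their inverses, with exceptional divisors $E_1,\dots,E_l$ and with centres disjoint from a common dense open subscheme $U$, for which the following holds. There are integers $N\ge2$ and $j_1,\dots,j_N\in[0,l]$, and integral divisors $A_{1,j},\dots,A_{N,j}$ on $W_j$ supported outside $U$, such that:
\begin{enumerate}
\item[(i)] $(A_{a,0})_a=(G_X,0,\dots,0)$ and $(A_{a,l})_a=(0,\dots,0,G_Y)$;
\item[(ii)] $A_{a,j}-A_{a,j-1}=d_{a,j}E_j$, where $d_{a,j}>0$ for $j\le j_a$ and $d_{a,j}<0$ for $j>j_a$;
\item[(iii)] the divisors $L_j=K_{W_j}-\sum_aA_{a,j}$ satisfy $L_0\ge L_1\ge\dots\ge L_l$.
\end{enumerate}
\end{prop}

The idea is to let one divisor carry almost all of the discrepancy during each step of a weak factorization. Between two steps, trivial blow-ups hand the discrepancy over to the next divisor.

\begin{proof}
\textit{Step 1: a weak factorization.} Choose a dense open subscheme $U$ on which $f$ is an isomorphism and which avoids $G_X$ and $G_Y$. Apply Lemma \ref{ascent} to $Y$, with $T$ a point, to get $Y'$. Then apply it to $X$, with $T=Y'$, to get $X'$. By \cite{AKMW}, Theorem 0.3.1, the morphism $X'\to Y'$ factors as
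\[ X'=V_1\dashrightarrow V_2\dashrightarrow\dots\dashrightarrow V_{N-1}=Y'\]
with the following properties. Each $V_i$ is smooth and projective, maps to $Y'$, and has snc boundary $D_i=V_i\setminus U$. Each step or its inverse is the blow-up of a smooth irreducible centre which lies in the boundary and has normal crossings with it. This defines $N$.

Call a $\QQ$-divisor on $V_i$ \emph{positive} if it is supported on $D_i$ and has a positive coefficient along every component of $D_i$. Log discrepancies over an orbifold are positive. Hence the divisors
\[ \alpha=K_{V_1}+D_1-K_X,\quad \beta=K_{V_{N-1}}+D_{N-1}-K_Y,\quad \psi_i=K_{V_i}+D_i-K_Y+G_Y\]
are positive. We have $\beta+G_Y=\psi_{N-1}$, and the hypothesis says $\alpha+G_X\le\psi_1$.

\textit{Step 2: a solution with rational coefficients.} Let $\varepsilon>0$ be a small rational number. On each $V_i$ we define an incoming tuple $(B_{a,i})_{a=1}^N$ and an outgoing tuple $(B'_{a,i})_{a=1}^N$ of $\QQ$-divisors. Put $\lambda_a=\varepsilon^{a-1}$ for $2\le a\le N$ and $\lambda_1=1-\sum_{a\ge2}\lambda_a$. The first and the last tuple are
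\begin{align*}
(B_{a,1})_a&=(\lambda_1\alpha+G_X,\ \lambda_2\alpha,\ \dots,\ \lambda_N\alpha),\\
(B'_{a,N-1})_a&=(\lambda_N\beta,\ \dots,\ \lambda_2\beta,\ \lambda_1\beta+G_Y).
\end{align*}

Now let $2\le i\le N-1$. One of $V_{i-1}$ and $V_i$ is a blow-up $\pi$ of the other. Let $E$ be its exceptional divisor and $D$ the boundary of the lower variety. The two pairs
\[ (D,\ \pi^*D+\tfrac13E)\qquad\text{and}\qquad(D,\ \pi^*D-\tfrac12E)\]
consist of positive divisors, since the centre lies in $D$. Order each pair so that its member on $V_{i-1}$ comes first. Then one pair increases and the other decreases. For $a\neq i$ define $(B'_{a,i-1},B_{a,i})$ to be $\varepsilon^{|a-i|}$ times the increasing pair if $a>i$, and $\varepsilon^{|a-i|}$ times the decreasing pair if $a<i$. The entries with $a=i$ are defined by
\[ \sum_aB'_{a,i-1}=\psi_{i-1},\qquad\sum_aB_{a,i}=\psi_i.\]
Since $\psi_i-\psi_{i-1}$ is a multiple of $E$, so is $B_{i,i}-B'_{i,i-1}$. Its coefficient is a polynomial in $\varepsilon$ with linear term $\pm\varepsilon/6$. It is therefore nonzero for small $\varepsilon$.

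For $1\le i\le N-1$, the divisors $\varepsilon^{-|a-i|}B_{a,i}$ and $\varepsilon^{-|a-i-1|}B'_{a,i}$ tend to positive divisors as $\varepsilon\to0$. So we can fix $\varepsilon$ such that:
\begin{enumerate}
\item[(a)] $B'_{a,i}-B_{a,i}$ is positive for $a>i$, and $B_{a,i}-B'_{a,i}$ is positive for $a\le i$;
\item[(b)] for $2\le i\le N-1$, the difference $B_{a,i}-B'_{a,i-1}$ is a nonzero multiple of the exceptional divisor. The multiple is positive for $a>i$ and negative for $a<i$.
\end{enumerate}

\textit{Step 3: the two ends.} Take a large $b$ and a sufficiently divisible $m\ge b$. In particular, $m$ should clear the denominators of all divisors in Step 2. Lemma \ref{ascent} gives weighted blow-ups leading from $X$ to $X'(m)$. Their exceptional divisors satisfy
\[ \sum_j\delta_jE_j=K_{X'(m)}-K_X=\alpha-\tfrac1mD_1,\]
where $\delta_j\ge b-1$ is the number $|w|-1$ of the $j$-th blow-up. By rounding, choose integers $d_{a,j}$ with $\sum_ad_{a,j}=\delta_j$ and $|d_{a,j}-\lambda_a\delta_j|\le1$. They are positive for large $b$.

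Start from $(G_X,0,\dots,0)$ and add $d_{a,j}E_j$ to the $a$-th entry at the $j$-th step. Along these steps $L_j=K_X-G_X$ is constant. The tuple reached on $X'(m)$ has sum $\alpha+G_X-\frac1mD_1$. It tends to $(B_{a,1})_a$ as $b\to\infty$, because $0\le\sum_jE_j\le\alpha/(b-1)$.

Do the same on $Y$, with the $\lambda_a$ in reverse order and starting from $(0,\dots,0,G_Y)$, and read the result backwards. This gives steps from $Y'(m)$ down to $Y$ along which every entry decreases and $L_j=K_Y-G_Y$. The tuple on $Y'(m)$ has sum $\psi_{N-1}-\frac1mD_{N-1}$ and tends to $(B'_{a,N-1})_a$.

\textit{Step 4: the middle part.} Replace the first and the last tuple of Step 2 by those of Step 3. In every other tuple on $V_i$, subtract $\frac1mD_i$ from the first entry. All tuples are now integral on $V_i(m)$. Across a blow-up the boundary changes by a multiple of the exceptional divisor, so the differences in (b) are still multiples of that divisor. The sign conditions in (a) and (b) are strict, so they persist for large $b$.

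The sum of every tuple has dropped by exactly $\frac1mD_i$. Hence $K_{V_i(m)}$ minus this sum equals $K_X-G_X$ for the first tuple, and $K_Y-G_Y$ for all the others.

On $V_i(m)$ we pass from the incoming to the outgoing tuple by one trivial blow-up along each boundary component. At that step we change the coefficients of this component only. From $V_{i-1}(m)$ to $V_i(m)$ we pass by a single weighted blow-up or its inverse, using Lemma \ref{roots}. Together with Step 3 this gives a factorization satisfying (i) and (iii).

Finally, consider the $a$-th entry for $2\le a\le N-1$. By (a), (b) and Step 3, it increases at every step before $V_{a-1}(m)\dashrightarrow V_a(m)$ and decreases at every later step. At that step itself it changes by a nonzero amount, and either sign is compatible with (ii). The first entry increases until $X'(m)$ is reached and decreases afterwards. The last entry increases until the descent from $Y'(m)$ begins. This proves (ii).
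\end{proof}

\section{The compactifications}

Throughout this section we fix the data of Proposition \ref{unimodal}.

\subsection{Construction}
Let $\fW_j$ be the wall of the $j$-th step. It contains $W_{j-1}$ and $W_j$ as open substacks. Glue the walls successively along the $W_j$. The result is a smooth stack
\[ \fW=\fW_1\cup_{W_1}\fW_2\cup_{W_2}\dots\cup_{W_{l-1}}\fW_l\]
of finite type with separated diagonal. For $j<j'$ we have $\fW_j\cap\fW_{j'}=W_j\cap\dots\cap W_{j'-1}$. For $i\le i'$ we consider the open substack
\[ \fW_{[i,i']}=W_i\cup\fW_{i+1}\cup\dots\cup\fW_{i'}.\]

By (ii), the divisors $A_{a,j}$ are the restrictions of a divisor $\fA_a$ on $\fW$. Put $\fA_0=0$. Let $\rho:\mathbb{P}\to\fW$ be the bundle of lines in $\bigoplus_{a=0}^N\ho(\fA_a)$, with homogeneous coordinates $p_0,\dots,p_N$. Over $U$ it is $U\times\mathbb{P}^N$, with affine coordinates $t_a=p_a/p_0$.

For $0\le j\le l$ put $j_0=j$, and define an open substack of $\mathbb{P}$ by
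\begin{equation}\label{defM}
M_j=\bigcup_{\substack{0\le a,b\le N\\ j_a\le j_b}}\ \{p_ap_b\neq0\}\cap\rho^{-1}\big(\fW_{[j_a,j_b]}\big).
\end{equation}
The term $a=b=0$ is the total space of $\bigoplus_{a\ge1}\ho(A_{a,j})$ over $W_j$. By (i) we get
\begin{equation}\label{ends}
M_0\supset\VV(G_X)\times\Af^{N-1},\qquad M_l\supset\Af^{N-1}\times\VV(G_Y).
\end{equation}
Every $M_j$ contains $U\times\mathbb{P}^N$, and the birational map $M_0\dashrightarrow M_l$ is $f\times\Id$.

\subsection{Compactness}
We isolate the place where unimodality enters.

\begin{lemma}\label{minimax}
Let $\varphi_0,\dots,\varphi_N$ be continuous rational piecewise linear functions on a compact interval $J$ with rational endpoints, and let $c_0,\dots,c_N\in J\cap\QQ$. Assume that $\varphi_0$ is constant. For $a\ge1$, assume that $\varphi_a$ increases strictly to the left of $c_a$ and decreases strictly to the right of it. Let $I(s)$ be the set of indices $a$ for which $\varphi_a(s)$ is minimal. Then there is exactly one $s\in J$ such that
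\[ c_a\le s\le c_b\qquad\text{for some }a,b\in I(s),\]
and this $s$ is rational.
\end{lemma}
\begin{proof}
Consider the set of $s$ with $s\le c_b$ for some $b\in I(s)$, and the set of $s$ with $s\ge c_a$ for some $a\in I(s)$. Both are finite unions of closed rational intervals. They cover $J$, and each contains an endpoint of $J$. Hence they have a rational point in common.

Suppose that $s<s'$ are two solutions. Choose $a\in I(s)$ with $c_a\le s$ and $b\in I(s')$ with $c_b\ge s'$. Then
\[ \varphi_b(s')\le\varphi_a(s')\le\varphi_a(s)\le\varphi_b(s)\le\varphi_b(s').\]
Since $c_a<c_b$, the indices $a$ and $b$ are not both zero. So the second or the fourth inequality is strict, which is absurd.
\end{proof}

\begin{prop}\label{compact}
Every $M_j$ is a compact orbifold.
\end{prop}
\begin{proof}
The stack $M_j$ is smooth, irreducible and of finite type, and it has separated diagonal. Its stabilizers are finite away from the cores. Consider a point of $M_j$ over the core of $\fW_i$. By (\ref{defM}) there are $a,b$ with $p_ap_b\ne0$ and $j_a<i\le j_b$. Put $d_{0,i}=0$. Then $d_{a,i}\le0\le d_{b,i}$, and at least one inequality is strict because $a\ne b$. So $p_b/p_a$ has nonzero degree, and the stabilizer is finite. Thus $M_j$ is a Deligne--Mumford stack.

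We use the valuative criterion, which may be tested on a dense open subscheme \cite{St}. Let $R=k[[z]]$ with $k$ algebraically closed, and let $K$ be its fraction field. Take a $K$-point $(\gamma,t_1,\dots,t_N)$ of $U\times\Gm^N$. Allowing finite extensions of $R$, we must show that it has exactly one extension to $M_j$ up to isomorphism. We extend $\ord$ to these finite extensions, so that it can take any rational value.

We may assume that $\gamma$ extends to every $W_i$. These extensions are unique. Let $\nu_i$ be the number attached to the $i$-th wall by Lemma \ref{arcs}, and put $s_0=0$ and $s_i=\nu_1+\dots+\nu_i$. An extension of $\gamma$ to $\fW$ factors through some $\fW_i$, since $R$ is local. By Lemma \ref{arcs}, the extensions to $\fW_i$ are parametrized by the rational points $s$ of $[s_{i-1},s_i]$. Here the order of $\fE$ is $s-s_{i-1}$ for a blow-up and $s_i-s$ for a blow-down. Such an extension lies in $W_{i-1}$ exactly when $s=s_{i-1}$, and in $W_i$ exactly when $s=s_i$.

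By the description of the overlaps $\fW_i\cap\fW_{i'}$, the extensions $\gamma_s$ to $\fW$ therefore correspond bijectively to the rational points of $J=[0,s_l]$. Moreover,
\[ \gamma_s\text{ factors through }\fW_{[i,i']}\iff s_i\le s\le s_{i'}.\]
Each $\gamma_s$ has a unique lift to $\mathbb{P}$ which extends the given point. Put $\varphi_0=0$ and
\[ \varphi_a(s)=\ord t_a+\ord\gamma_s^*\fA_a\qquad(a\ge1).\]
The coordinate $p_a$ is nonzero at the closed point of this lift if and only if $\varphi_a(s)$ is minimal among $\varphi_0(s),\dots,\varphi_N(s)$. On $[s_{i-1},s_i]$ the function $\varphi_a$ is linear of slope $d_{a,i}$. By (ii), the hypotheses of Lemma \ref{minimax} hold with $c_a=s_{j_a}$. By (\ref{defM}), the lift factors through $M_j$ if and only if $c_a\le s\le c_b$ for some $a,b\in I(s)$. The lemma shows that this happens for exactly one $s$.
\end{proof}

\subsection{Crossing the walls}

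\begin{prop}\label{crossing}
The map $M_{j-1}\dashrightarrow M_j$ is a weighted flip, and it is a weighted flop if $L_{j-1}=L_j$. The same holds for the open substacks $M^\circ_{j-1}$ and $M_j^\circ$ defined by $p_0\ne0$.
\end{prop}
\begin{proof}
The open substack $\{p_0\ne0\}\cap\rho^{-1}(\fW_j)$ is the total space of $\bigoplus_{a\ge1}\ho(\fA_a)$ over $\fW_j$. It has the form $[Q/\Gm]$. Here $Q=\Spec\cR$ is smooth and affine over the lower of $W_{j-1}$ and $W_j$, and $\cR$ is locally generated by $e$, the $x_i'$ and the $p_a/p_0$. Put
\[ \fM=M_{j-1}\cup M_j\cup[Q/\Gm]\subset\mathbb{P}.\]

We determine $\fM\setminus M_{j-1}$. Along $p_0=0$ the stacks $M_{j-1}$, $M_j$ and $\fM$ agree. Take a point with $p_0\ne0$ lying over $x\in\fW$. Let $[i,i']$ be the smallest interval containing $j-1$ and all $j_a$ with $a\ge1$ and $p_a\ne0$. The point lies in $M_{j-1}$ if and only if $x\in\fW_{[i,i']}$. It lies in $\fM$ if and only if $x\in\fW_{[i,\max(i',j)]}$. This gives the first of the following formulas, and the second follows by symmetry:
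\begin{align*}
\fM\setminus M_{j-1}&=\{p_0\ne0,\ x\in\fW_j\setminus W_{j-1},\ p_a=0\text{ for all }a\ge1\text{ with }j_a\ge j\},\\
\fM\setminus M_{j}&=\{p_0\ne0,\ x\in\fW_j\setminus W_{j},\ p_a=0\text{ for all }a\ge1\text{ with }j_a<j\}.
\end{align*}

Suppose that $W_{j-1}$ is the blow-up of $W_j$. On $\fW_j$ we have $\fA_a=\pi^*A_{a,j}-d_{a,j}\fE$, so $p_a/p_0$ has degree $d_{a,j}$. Also $\fW_j\setminus W_{j-1}=\{x'=0\}$ and $\fW_j\setminus W_j=\{e=0\}$. By (ii), the two displayed loci are cut out by $\cR_{>0}$ and $\cR_{<0}$ respectively. Their intersection $F$ is the centre of the blow-up. Both $\eta^+$ and $\eta^-$ are positive, and
\[ (\eta^+-\eta^-)E_j=\Big(|w|-1+\sum_ad_{a,j}\Big)E_j=L_{j-1}-L_j\ge0.\]

Suppose instead that $W_j$ is the blow-up of $W_{j-1}$. We reverse the grading, so that $e$, $x_i'$ and $p_a/p_0$ have degrees $1$, $-w_i$ and $d_{a,j}$. The two loci are again cut out by $\cR_{>0}$ and $\cR_{<0}$, and
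\[ (\eta^+-\eta^-)E_j=\Big(1-|w|+\sum_ad_{a,j}\Big)E_j=L_{j-1}-L_j\ge0.\]
For the last assertion of the proposition, intersect $\fM$ with $\{p_0\ne0\}$.
\end{proof}

Combining Propositions \ref{unimodal}, \ref{compact} and \ref{crossing} with (\ref{ends}) gives the general factorization theorem.

\begin{theorem}\label{general}
Let $f:X\dashrightarrow Y$ be a birational map of projective orbifolds. Let $G_X$ and $G_Y$ be effective divisors with $K_X-G_X\ge K_Y-G_Y$. For some $N$ there are compactifications of $\VV(G_X)\times\Af^{N-1}$ and $\Af^{N-1}\times\VV(G_Y)$ between which $f\times\Id$ is a composition of weighted flips of compact orbifolds. If $K_X-G_X=K_Y-G_Y$, all of them are weighted flops.
\end{theorem}

Indeed, in the case of equality we have $L_0=L_l$, so all the $L_j$ coincide by (iii).

\section{Derived categories and K-equivalence}

It remains to recover the canonical divisor from a functor and to collect the consequences. The next argument adapts the one Kawamata gave for equivalences \cite{Ka02}.

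\begin{prop}\label{converse}
Let $f:X\dashrightarrow Y$ be a birational map of projective orbifolds, and let $\overline X$ and $\overline Y$ be compactifications of $X\times\Af^N$ and $Y\times\Af^N$. If a fully faithful Fourier--Mukai functor $\Phi:\Der(\overline Y)\to\Der(\overline X)$ extends $f\times\Id$, then $K_X\ge K_Y$.
\end{prop}
\begin{proof}
Let $P$ be the kernel of $\Phi$ and let $n=\dim\overline X$. By Serre duality, the right adjoint $\Phi^R$ has kernel $P^\vee\otimes\omega_{\overline Y}[n]$ and the left adjoint $\Phi^L$ has kernel $P^\vee\otimes\omega_{\overline X}[n]$. Full faithfulness gives a natural transformation $\Phi^R\cong\Phi^L\Phi\Phi^R\to\Phi^L$, which is invertible on the image of $\Phi$. It corresponds to a morphism
\[ u:P^\vee\otimes\omega_{\overline Y}\longrightarrow P^\vee\otimes\omega_{\overline X}.\]
The image of $\Phi$ contains $\ho_x$ for general $x$. So $u$ is an isomorphism over a dense open subset of $\overline X$.

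Over a dense open subset of $\overline Y$, the derived fibres of $P$ are structure sheaves of points. There $P$ is a line bundle on the graph of $f\times\Id$ (compare \cite{Hu}, Corollary 5.23), and so is $\mathcal H^n(P^\vee)$.

Choose a projective orbifold $Z$ with birational morphisms to $X$ and $Y$ compatible with $f$. Pull $\mathcal H^n(u)$ back along $Z\times\Af^N\to\overline Y\times\overline X$ and take double duals. We obtain a line bundle $\mathcal L$ on $Z\times\Af^N$ and a nonzero map $\mathcal L\otimes\omega_Y\to\mathcal L\otimes\omega_X$. Restricting to a general copy of $Z$ shows that $K_X-K_Y$ is linearly equivalent to an effective divisor $G$ on $Z$.

The effective divisors $K_{Z/Y}$ and $K_{Z/X}+G$ are therefore linearly equivalent. But $H^0(Z,\ho(K_{Z/Y}))=\mathbb{C}$, because the direct image of $\omega_Z$ on $Y$ is $\omega_Y$. So the two divisors are equal, and $K_X-K_Y=G\ge0$.
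\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainineq}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{general} with $G_X=G_Y=0$. The implication (2)$\Rightarrow$(3) follows from Proposition \ref{windows}. For (3)$\Rightarrow$(1) apply Proposition \ref{converse} to the functor and, if it is an equivalence, also to its inverse.
\end{proof}

\noindent\textbf{Remark.} If $Y$ is a smooth projective variety with $K_Y$ nef, the negativity lemma gives $K_X\ge K_Y$ for every smooth projective $X$ birational to $Y$. So Theorem \ref{mainineq} says that the derived category of a smooth minimal model embeds stably into that of every other smooth model.

\begin{proof}[Proof of Corollary \ref{CY}]
Define canonical divisors by a holomorphic volume form on $X$. It is a volume form on $Y$ as well, so $K_X=K_Y=0$. Carry out the construction with $G_X=G_Y=0$. Then all $L_j$ vanish. The divisor $K_\fW-\sum_a\fA_a$ restricts to $L_j$ on $W_j$. The cores have codimension at least two, so this divisor is zero. Hence the total space of $\bigoplus_{a\ge1}\ho(\fA_a)$ has trivial canonical bundle, and so do its open substacks $M_0^\circ\supset X\times\Af^N$ and $M_l^\circ\supset Y\times\Af^N$. These two orbifolds are derived equivalent by Propositions \ref{crossing} and \ref{windows}.
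\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
We first check that stable crepant models exist. Take a log resolution of $Z$ with exceptional divisors $D_i$ and discrepancies $a_i>-1$. Let $X$ be its root stack of order $m$ along the $D_i$. Then $K_{X/Z}=\sum(a_i+1-\frac1m)D_i$, and this divisor is effective and integral on $X$ for sufficiently divisible $m$.

Now write $V=\VV(G_X)$ and $V'=\VV(G_Y)$, where $G_X=K_{X/Z}$ and $G_Y=K_{Y/Z'}$. Then $K_X-G_X=K_Z\ge K_{Z'}=K_Y-G_Y$. The assertion follows from Theorem \ref{general} and Proposition \ref{windows}.
\end{proof}

For a K-equivalence, Theorem \ref{main} gives one smooth and proper category with two thick subcategories, namely the complexes supported on the boundaries of $\overline X$ and of $\overline Y$. The two quotients are $\Der(X\times\Af^N)$ and $\Der(Y\times\Af^N)$. This suggests an approach to the original conjecture for minimal models.

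\medskip
\noindent\textbf{Question.} \textit{Suppose that $K_X$ is nef. Can the compactifications be chosen so that an autoequivalence extending the identity carries one of these subcategories to the other? Can they be chosen to be projective?}

\end{document}
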